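\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{Theo}{Theorem}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Theo]{Definition}
\newtheorem{Rem}[Theo]{Remark}
\newtheorem*{Intuit}{Strategy of the proof (informal)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nm}[1]{\Vert #1 \Vert}

\title{Stability of Minkowski space in ghost-free massive gravity}
\author{Claude}
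\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
We study the vacuum equations of de Rham--Gabadadze--Tolley massive gravity with a flat reference metric. We allow every choice of the mass terms for which Minkowski space is a solution and the squared graviton mass is positive. We prove that small localized initial data satisfying the constraints, without any symmetry, give rise to global, causally geodesically complete solutions, which decay like $t^{-3/2}$ and scatter to solutions of the Fierz--Pauli equations. The proof goes through an augmented system which is symmetric hyperbolic, and whose unphysical modes are controlled by the nonlinear constraint equations.
\end{abstract}

\tableofcontents

\section{Introduction}

The equation studied in this article is the vacuum equation of ghost-free massive gravity, due to de Rham, Gabadadze and Tolley \cite{dRGT}:
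\begin{equation}\label{dRGT}
\mathrm{Ein}(g)+\sum_{n=0}^3\beta_n\sum_{k=0}^n(-1)^k e_{n-k}(X)\,X^k=0,\qquad X=\sqrt{g^{-1}\eta}.
\end{equation}
The unknown $g$ is a Lorentzian metric on $\R^{1+3}$, $\eta=\mathrm{diag}(-1,1,1,1)$ is a fixed reference metric, and $\mathrm{Ein}(g)$ is the Einstein tensor with one index raised. The square root is the one close to the identity, and $e_n(X)$ is the $n$-th elementary symmetric function of its eigenvalues. The Lagrangian is $\mathrm{Scal}(g)-2\sum\beta_ne_n(X)$. Our only assumption on the real constants $\beta_n$ is
\begin{equation}\label{hyp}
\beta_0+3\beta_1+3\beta_2+\beta_3=0,\qquad m^2:=\beta_1+2\beta_2+\beta_3>0 .
\end{equation}
It says that $g=\eta$ is a solution, and that the linearization at this solution is the Fierz--Pauli system with mass $m>0$:
\begin{equation}\label{FP}
h^a{}_a=0,\qquad \partial^ah_{ab}=0,\qquad(\partial_t^2-\Delta+m^2)h_{ab}=0 .
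\end{equation}
Our aim is to prove that $g=\eta$ is globally stable for the nonlinear equation.

Since $\eta$ is fixed, no freedom is left to impose wave coordinates, and \eqref{dRGT} is not visibly hyperbolic. We therefore enlarge the set of unknowns. Let $\theta^a=(X^{-1})^a{}_b\,dx^b$, which is an orthonormal coframe for $g$. Let $\omega^{ab}$ and $R^{ab}$ be its connection and curvature forms. They satisfy
\begin{equation}\label{aug}
\left\{\begin{array}{l}
d\theta^a=-\omega^a{}_b\wedge\theta^b,\\
d\omega^{ab}=R^{ab}-\omega^a{}_c\wedge\omega^{cb},\\
dR^{ab}=-\omega^a{}_c\wedge R^{cb}-\omega^b{}_c\wedge R^{ac}.
\end{array}\right.
\end{equation}
We regard $\theta,\omega,R$ as independent, and we measure their distance to the flat solution by
\[
U=(h,\omega,W),\qquad h^a=\theta^a-dx^a,\qquad W^{ab}=R^{ab}+\tfrac{m^2}{2}\big(dx^a\wedge h^b-dx^b\wedge h^a\big).
\]
Equation \eqref{dRGT} and its consequences become algebraic relations on $U$. They define a set $\cM$, which is a manifold of dimension $35$ near $0$ (Section \ref{sec_aug}). We call \eqref{aug}, for $\cM$-valued maps, the \emph{augmented system}. Its pull-back to a slice $\{t=\mathrm{const}\}$ contains no time derivative and forms the \emph{constraint equations}. An initial datum $U_0:\R^3\to\cM$ is \emph{admissible} if it satisfies them. Every solution of \eqref{dRGT} induces an admissible datum, and the small admissible data are parametrized by the data of \eqref{FP} (Proposition \ref{prop_data}).

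\begin{Theo}\label{th_intro}
Assume \eqref{hyp}. Let $U_0$ be an admissible initial datum for which
\[
\nm{U_0}_{H^{15}},\qquad\nm{\langle x\rangle^2U_0}_{H^5}
\]
are small enough, in terms of the $\beta_n$ only. Then $U_0$ is induced by a solution $g$ of \eqref{dRGT} defined on all of $\R^{1+3}$. This spacetime is causally geodesically complete. The $L^\infty$ norms of $g-\eta$, of its first derivatives and of its curvature are $O(\langle t\rangle^{-3/2})$, and $g-\eta$ is asymptotic to solutions of \eqref{FP} as $t\to\pm\infty$.
\end{Theo}

\paragraph{Comparison with earlier work}
In general relativity, the stability of Minkowski space is a theorem of Christodoulou and Klainerman \cite{CK}. Lindblad and Rodnianski \cite{LR} gave a proof in wave coordinates, and massive scalar matter was included in \cite{LM,IP}. These proofs rely on the gauge freedom of the Einstein equations.

A generic nonlinear mass term for the graviton propagates a sixth degree of freedom, with negative energy \cite{BD}. The mass terms in \eqref{dRGT} remove it \cite{dRGT,HR}, but this count does not decide whether flat space is stable. Volkov \cite{Vo} examined that question by computing the energy of spherically symmetric data. He found it unbounded from below in general, but positive on the regular asymptotically flat examples, and he suggested that the latter belong to a stable sector. Theorem \ref{th_intro} proves stability for small localized data. We know of no earlier global stability theorem for \eqref{dRGT}, for any value of the $\beta_n$.

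The closest works concern the local Cauchy problem; see \cite{dR} for a recent survey. De Rham, Ko\.zuszek, Tolley and Wiseman \cite{dRKTW} gave a dynamical formulation when $\beta_3=0$, and obtained a well-posed system by adding dissipative terms to the equations. For the minimal model $\beta_2=\beta_3=0$, Ko\.zuszek and Wiseman \cite{KW} found a first order system which is strongly hyperbolic at the Minkowski solution. On nearby backgrounds they verified the hyperbolicity condition at generic points and in generic directions, and conjectured well-posedness. A global argument requires energy estimates without loss of derivatives, uniformly near $\eta$. We obtain them, for all $\beta_n$ satisfying \eqref{hyp}, from a different system.

Our scheme of proof is taken from the work of Anjolras \cite{An} on the constant states of the Born--Infeld equations. There, Brenier's augmented system \cite{Br} provides a symmetric hyperbolic structure at the cost of additional modes which do not disperse. The key observation of \cite{An} is that the nonlinear constraint equations express exactly these modes as quadratic functions of the solution. We use this mechanism both for the decay estimate and for the energy estimate. The null structure needed in \cite{An} is replaced here by the mass, which excludes time resonances and allows the normal form of Shatah \cite{Sh}.

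The coframe form of \eqref{dRGT} is well known \cite{HiR}. The algebraic relations defining $\cM$ are the covariant constraints of Deser, Sandora, Waldron and Zahariade \cite{DSWZ}, which extend those of \cite{DMZ}. The curvature is already an independent unknown in \cite{DSWZ}, where it serves to compute characteristics, and the same choice underlies Friedrich's hyperbolic reductions of the Einstein equations \cite{Fr}. The main new ingredient is a quadratic identity between these relations (Lemma \ref{lem_syz}), from which we build a symmetrizer. The construction is modeled on canonical energy currents \cite{Ch} and on the Bel--Robinson tensor. To show that the constraints are preserved we use parabolic constraint damping, an idea from numerical analysis \cite{Ma,Fi}. The damping term vanishes identically on our solutions.

\section{Outline of the article}

Section \ref{sec_struct} contains everything that is specific to massive gravity. In Subsection \ref{sec_aug} we define $\cM$ and show that the augmented system is equivalent to \eqref{dRGT}. In Subsection \ref{sec_sym} we extract from it a symmetric hyperbolic system for a coordinate $u\in\R^{35}$ on $\cM$. In Subsection \ref{sec_lin} we study the symbol of the constraint equations and decompose
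\[
u=u^++u^-+u^0 .
\]
The parts $u^\pm$ have five components each and solve half Klein--Gordon equations. The part $u^0$ has $25$ components. We never use its evolution equation, because the constraints give it as a quadratic expression of $u$, with no loss of derivative. Subsection \ref{sec_pres} shows that the constraints are preserved, and Subsection \ref{sec_data} solves them at the initial time.

In Section \ref{sec_main} we restate the theorem and reduce it to an a priori estimate, which propagates the bounds
\[
\nm{u}_{H^N}\lesssim\delta,\qquad\nm{u}_{W^{1,\infty}}\lesssim\delta\langle t\rangle^{-3/2},\qquad\nm{u^0}_{H^N}\lesssim\delta^2\langle t\rangle^{-3/2}.
\]
The constants implicit in $\lesssim$ depend only on $N$ and the $\beta_n$. Section \ref{sec_ineq} gathers the inequalities that we need. Section \ref{sec_energy} treats $u^0$ and the energy, Section \ref{sec_decay} the decay, and Section \ref{sec_asym} scattering and completeness.

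\section{Structure of the equations}\label{sec_struct}

\paragraph{Notation}
Indices $a,b,c$ run from $0$ to $3$ and are moved with $\eta$, indices $i,j,l$ run from $1$ to $3$, and $t=x^0$. Let $\cA$ be the exterior algebra on the eight anticommuting generators $dx^0,\dots,dx^3,v_0,\dots,v_3$. Wedge signs are omitted. The subspace $\cA^{p,q}$ has degree $p$ in the $dx^a$ and $q$ in the $v_a$, and its parity is that of $p+q$. The monomials are orthonormal for a Euclidean norm $|\cdot|$. We denote by $I_c$ the interior product with $\partial_c$, that is the odd derivation with $I_cdx^a=\delta^a_c$ and $I_cv_a=0$. We set
\[
\mu=m^2/2,\qquad f^a=dx^a,\qquad\mathbf v=v_0v_1v_2v_3,\qquad\Xi=dx^0dx^1dx^2dx^3\,\mathbf v=\prod_{a}(dx^av_a),
\]
\[
f=f^av_a,\quad\theta=\theta^av_a,\quad\omega=\tfrac12\omega^{ab}v_av_b,\quad R=\tfrac12R^{ab}v_av_b,\quad h=\theta-f,\quad W=R-\mu fh .
\]
The elements $f,\theta,h,R,W$ are even, so they commute with everything. The unknown $U=(h,\omega,W)$ belongs to the $76$-dimensional space $\cU_0$, where
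\[
\cU_k=\cA^{1+k,1}\times\cA^{1+k,2}\times\cA^{2+k,2}.
\]

\subsection{The augmented system}\label{sec_aug}

By a \emph{polynomial} we mean an element of the free graded commutative algebra on the odd symbols $f^a,h^a,\omega^{ab},v_a$ and the even symbols $W^{ab}$, with $\omega^{ab}$ and $W^{ab}$ antisymmetric. A polynomial $Z$ has a value $Z(U)\in\cA$ at each $U\in\cU_0$. An identity between polynomials can also be evaluated in any larger exterior algebra, so it carries information even if its form degree exceeds $4$.

For $y\in\cU_k$ we define $Z'(U)y$ by the Leibniz rule for a derivation of parity $k$: one factor $h^a,\omega^{ab},W^{ab}$ at a time is replaced by the corresponding component of $y$, and the other factors are evaluated at $U$. For $k=0$ this is the usual differential.

Let $s$ be the odd derivation of the polynomials which kills $f^a,v_a$ and sends $\theta^a,\omega^{ab},R^{ab}$ to the right-hand sides of \eqref{aug}. With $s(U)=(sh,s\omega,sW)\in\cU_1$, the system \eqref{aug} reads
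\begin{equation}\label{aug2}
dU=s(U).
\end{equation}
For a scalar form $\alpha$ and any map $U$,
\begin{equation}\label{chain}
Z'(U)(\alpha y)=\alpha\,Z'(U)y,\qquad d(Z(U))=Z'(U)\,dU,\qquad(sZ)(U)=Z'(U)\,s(U).
\end{equation}
Finally, let $\iota_f$ and $\iota_\theta$ be the even derivations which send $v_a$ to $f_a$, respectively $\theta_a$, and kill the other symbols. For instance $\iota_\theta\omega=-\omega^{ab}\theta_bv_a$. Expanding \eqref{aug} gives
\begin{equation}\label{s2}
s\theta=\iota_\theta\omega,\qquad s^2\theta=\iota_\theta R,\qquad s^2\omega=0,\qquad s^2R=0 .
\end{equation}

The mass term is encoded in
\[
p=\tfrac16\big(\beta_0\theta^3+3\beta_1\theta^2f+3\beta_2\theta f^2+\beta_3f^3\big),\qquad M=\partial_fp=\tfrac12\big(\beta_1\theta^2+2\beta_2\theta f+\beta_3f^2\big).
\]
By \eqref{hyp}, at $\theta=f$ we have $p=0$ and $M=-\partial_\theta p=\mu f^2$. We introduce
\[
S=\iota_f\theta=\theta^af_a,\qquad K=M\omega,\qquad B=\iota_\theta R,\qquad G=\theta R+p .
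\]
Since $\iota_\theta f=-S$ and $\iota_\theta\theta=\iota_ff=0$, we have $B=\iota_\theta W+\mu(2f-\theta)S$.

\begin{Def}
Let $\mathcal Z=(P_1,Q_1,P_2,Q_2,P_3,Q_3)$, where
\[
\begin{array}{lll}
P_1=S,&P_2=sS,&P_3=-\iota_\theta W,\\[2pt]
Q_1=sK-\mu(2f-\theta)G,\qquad&Q_2=K,\qquad&Q_3=G .
\end{array}
\]
We set $\cM=\{U\in\cU_0:\mathcal Z(U)=0\}$. Equivalently, $\cM$ is the common zero set of $S,sS,K,sK,B,G$.
\end{Def}

In the terminology of \cite{DSWZ}, $S$, $K$ and $sK$ are the symmetry, vector and scalar constraints.

\begin{Lem}\label{lem_closed}
Let $U$ be any $C^2$ map with values in $\cM$, and let $\cE=dU-s(U)$. Then
\begin{equation}\label{idE}
\mathcal Z'(U)\cE=0,\qquad d\cE=-s'(U)\cE .
\end{equation}
\end{Lem}

\begin{proof}
By \eqref{s2}, the derivation $s^2$ sends each generator to a polynomial which vanishes where $B$ does. Hence $s^2Z=0$ on $\cM$ for every polynomial $Z$. This covers $s(sS)$, $s(sK)$ and $sB=s^2(s\theta)$. For $G$, let $\rho$ be the odd derivation with $\rho v_b=\omega^a{}_bv_a$ which kills the other symbols. Then $s+\rho$ kills $\theta$ and $R$, and sends $f$ to $-\iota_f\omega$. Therefore
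\begin{equation}\label{sG}
sG+\rho G=-M\iota_f\omega=-\iota_fK+(\partial_\theta M)S\omega,
\end{equation}
and $sG=0$ on $\cM$. Thus $s\mathcal Z=0$ on $\cM$. By \eqref{chain}, $\mathcal Z'(U)\cE=d(\mathcal Z(U))-(s\mathcal Z)(U)=0$. Likewise $d\cE=-s'(U)dU=-s'(U)\cE$, since $s'(U)s(U)=(s^2h,s^2\omega,s^2W)=0$.
\end{proof}

\begin{Prop}\label{prop_equiv}
Consider fields of class $C^4$ with $|h|$ small. If $g$ solves \eqref{dRGT}, then the associated $U$ takes values in $\cM$ and solves \eqref{aug2}. Conversely, every $\cM$-valued solution of \eqref{aug2} is associated with the solution $g=\eta_{ab}\theta^a\otimes\theta^b$ of \eqref{dRGT}.
\end{Prop}

\begin{proof}
The relation $S=0$ says that the matrix of $\theta$ is $\eta$-symmetric. Its square is then $\eta^{-1}g$, so this matrix is $X^{-1}$ and $f^a=X^a{}_b\theta^b$. Conversely $X^{-1}$, a power series in $\eta^{-1}g$, is $\eta$-symmetric. The first two lines of \eqref{aug} say that $\omega$ and $R$ are the Levi-Civita connection and its curvature, and the third is the Bianchi identity. In the frame $\theta$, the classical expression of the Einstein tensor as a $3$-form and the cofactor formula give
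\[
\theta^bv_a\,\theta R=\mathrm{Ein}(g)^b{}_a\,\frac{\theta^4}{24},\qquad
\theta^bv_a\,\frac{(\theta+\lambda f)^3}{6}=\mathrm{adj}(1+\lambda X)^b{}_a\,\frac{\theta^4}{24}.
\]
The coefficient of $\lambda^n$ in $\mathrm{adj}(1+\lambda X)$ is the inner sum in \eqref{dRGT}. So \eqref{dRGT} is equivalent to $G=0$, which proves the converse statement.

If $g$ is a solution, we have just seen that \eqref{aug2} holds and $S=G=0$. By \eqref{chain}, $sS=sG=0$ and $B=d^2\theta=0$. Then \eqref{sG} gives $\iota_fK=0$. Writing $K=\alpha\mathbf v$ for a $3$-form $\alpha$, this means $\alpha\,dx^a=0$ for all $a$. Hence $K=0$, and $sK=dK=0$.
\end{proof}

We have $\mathcal Z(0)=0$, and the linear parts at $U=0$ are
\begin{equation}\label{lin}
\begin{array}{lll}
P_1\simeq\iota_fh,&P_2\simeq\iota_f^2\omega,&P_3\simeq-\iota_fW,\\[2pt]
Q_1\simeq\mu^2f^3h,\qquad&Q_2\simeq\mu f^2\omega,\qquad&Q_3\simeq fW .
\end{array}
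\end{equation}
Let $\cT=\ker\mathcal Z'(0)\subset\cU_0$. The first column of \eqref{lin} says that $h$ is symmetric and traceless. The second says that the totally antisymmetric part and the trace of $\omega$ vanish. The third says that $W$ is an algebraic Weyl tensor. Hence $\dim\cT=9+16+10=35$.

\begin{Lem}\label{lem_manifold}
Near $0$, $\cM$ is the graph over $\cT$ of a smooth map: its points are $U=\Phi(u)=u+O(|u|^2)$, where $u\in\cT$ is the orthogonal projection of $U$.
\end{Lem}

\begin{proof}
The map $\mathcal Z$ takes values in a space of dimension $6+1+4+4+16+16=47$, and $\mathcal Z'(0)$ has rank $76-35=41$. The identity $\iota_\theta G=\theta B-SM$ can be written
\[
\Gamma_U\mathcal Z(U):=\iota_\theta Q_3+\theta P_3+\big(M-\mu\theta(2f-\theta)\big)P_1=0 .
\]
The linear map $\Gamma_U$ is onto the $6$-dimensional space $\cA^{4,2}$ for small $U$, because $\iota_f:\cA^{3,3}\to\cA^{4,2}$ is onto. So $\ker\Gamma_U$ has dimension $41$ and varies continuously, and $\ker\Gamma_0$ is the range of $\mathcal Z'(0)$. A projection $\pi$ onto $\ker\Gamma_0$ is injective on $\ker\Gamma_U$ for small $U$. Thus $\cM$ is locally the zero set of the submersion $\pi\mathcal Z$.
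\end{proof}

From now on we work in a ball $\{|u|<r\}$ of $\cT$. The radius $r$ will be reduced finitely many times, and all the coefficients below are smooth on a larger ball.

\subsection{Symmetric hyperbolic structure}\label{sec_sym}

\begin{Lem}\label{lem_syz}
The following identity between polynomials holds:
\[
P_1Q_1+P_2Q_2+P_3Q_3=0 .
\]
\end{Lem}

\begin{proof}
The polynomials $p\,\omega$ and $\theta R^2$ have degree $5$ in the $v_a$, so they vanish. Applying $\iota_\theta$, and using $\iota_\theta p=-SM$, we obtain
\[
p\,s\theta=SK,\qquad\theta RB=0 .
\]
Apply $s$ to the first relation. Since $sp=(\partial_\theta p)\,s\theta$ and $s\theta$ is odd, $(sp)(s\theta)=0$. We get $pB=(sS)K+S\,sK$. Adding the second relation gives
\[
BG=(sS)K+S\,sK .
\]
It remains to insert $B=-P_3+\mu(2f-\theta)S$.
\end{proof}

\begin{Intuit}
For Maxwell's equations in a medium, one has two closed $2$-forms, the field $P$ and the excitation $Q$. The energy identity comes from the symmetry of the pairing $P\wedge Q'$ between two states of the field. Lemma \ref{lem_syz} gives the same symmetry for the three pairs $(P_k,Q_k)$ taken together, at every point of $\cM$. At $U=0$ these pairs yield the energies of a scalar field, of a Maxwell field and of a Weyl field.
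\end{Intuit}

Fix $U\in\cM$, and abbreviate $P_k^y=P_k'(U)y$ and $Q_k^y=Q_k'(U)y$. For $w\in\cU_{-1}$, $y\in\cU_0$ and $Y\in\cU_1$, define real numbers by
\begin{equation}\label{defL}
\ell_U(w,y)\,\Xi=\sum_{k=1}^3\Big((I_0P_k^w)\,Q_k^y+P_k^y\,(I_0Q_k^w)\Big),\qquad
L_U(y,Y)=\sum_{c=0}^3\ell_U(I_cy,I_cY).
\end{equation}

\begin{Prop}\label{prop_sym}
For $U\in\cM$ and $0\le a\le3$, the bilinear form $(y,z)\mapsto L_U(y,dx^az)$ is symmetric on $\ker\mathcal Z'(U)$. Moreover, for $y=(h,\omega,W)\in\cT$,
\begin{equation}\label{pos}
L_0(y,dx^0y)=6\mu^2|h|^2+4\mu|\omega|^2+|W|^2 .
\end{equation}
\end{Prop}

\begin{proof}
\textbf{Symmetry.} Let $w,w'\in\cU_{-1}$. The parity of $P_k^w$ is given by the sign $\sigma_k$, where $(\sigma_1,\sigma_2,\sigma_3)=(-1,1,-1)$. Adjoin two odd generators $\alpha,\alpha'$ to $\cA$ and evaluate Lemma \ref{lem_syz} at $U+\alpha w+\alpha'w'$. Since $U\in\cM$, the value of $P_k$ is $\alpha P_k^w+\alpha'P_k^{w'}$ modulo $\alpha\alpha'$, and similarly for $Q_k$. The coefficient of $\alpha\alpha'$ gives
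\begin{equation}\label{recip}
\sum_k\sigma_k\big(P_k^wQ_k^{w'}-P_k^{w'}Q_k^w\big)=0 .
\end{equation}
Set
\[
J(w,w')=\sum_k\Big(\sigma_k(I_0P_k^w)\,Q_k^{w'}-P_k^{w'}(I_0Q_k^w)\Big).
\]
The difference $J(w,w')-J(w',w)$ is $I_0$ applied to the left-hand side of \eqref{recip}. So $J$ is symmetric. Moving $dx^a$ across $I_0P^w_k$ produces the sign $-\sigma_k$, and \eqref{chain} then gives
\[
dx^aJ(w,w')=-\ell_U(w,dx^aw')\,\Xi .
\]
If $z\in\ker\mathcal Z'(U)$, then $\ell_U(\cdot,z)=0$. As $I_c(dx^az)=\delta_c^az-dx^aI_cz$, we find
\begin{equation}\label{LJ}
L_U(y,dx^az)\,\Xi=\sum_{c=0}^3dx^aJ(I_cy,I_cz),
\end{equation}
and the right-hand side is symmetric in $(y,z)$.

\textbf{Positivity.} Let $*$ be the Hodge star of $\eta$, normalized by $F'(*F)\mathbf v=\eta(F',F)\,\Xi$. For a scalar $n$-form $F$, separating the terms with and without $dx^0$ gives
\begin{equation}\label{hodge}
dx^0\Big((I_0F)(*F)-(-1)^nF\,I_0(*F)\Big)\mathbf v=-|F|^2\,\Xi .
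\end{equation}
Take $U=0$, $y=(h,\omega,W)\in\cT$ and $w=I_cy$. Put $F_1=(I_ch_a)\,dx^a$ and $F_2=\frac12(I_c\omega_{ab})\,dx^adx^b$. From \eqref{lin},
\[
P_1^w=F_1,\qquad Q_1^w=6\mu^2(*F_1)\mathbf v,\qquad P_2^w=2F_2,\qquad Q_2^w=-2\mu(*F_2)\mathbf v .
\]
The formulas for $Q_1^w,Q_2^w$ are checked by multiplying on the left by basis forms, using for instance $dx^0v_0f^3=6\,\Xi$ and $dx^0dx^1v_0v_1f^2=-2\,\Xi$. For the third pair, we apply $I_c$ to the relations $W^{ab}f_b=0$ and $fW=0$, and obtain
\[
P_3^w=(I_cW^{ab})f_bv_a=-W^a{}_cv_a,\qquad Q_3^w=fI_cW=-v_cW .
\]
The left and right duals of a Weyl tensor coincide, which reads $v_av_cW=(*W_{ac})\mathbf v$. So the term $k=3$ of $J(w,w)$ is
\[
-\sum_a\Big((I_0W^a{}_c)(*W_{ac})-W^a{}_c\,I_0(*W_{ac})\Big)\mathbf v .
\]
Applying \eqref{hodge} to the three terms,
\[
dx^0J(w,w)=\Big(6\mu^2|I_ch|^2+4\mu|I_c\omega|^2+\sum_a\eta^{aa}|W_{ac}|^2\Big)\Xi .
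\]
We sum over $c$. In the last term the pairs $(a,c)=(0,j)$ and $(j,0)$ cancel, which leaves $2\sum_{i<j}|W_{ij}|^2$. By duality $|W_{ij}|=|W_{0l}|$ when $\{i,j,l\}=\{1,2,3\}$, so this equals $|W|^2$.
\end{proof}

Since $\mu>0$, the formula $\langle y,z\rangle=L_0(y,dx^0z)$ defines a scalar product on $\cT$. Adjoints and orthogonality in $\cT$ and its complexification will refer to it. For $U=\Phi(u)$, define $A^a(u)$ and $F(u)$ by
\[
\langle y,A^a(u)z\rangle=L_U\big(\Phi'(u)y,\,dx^a\Phi'(u)z\big),\qquad\langle y,F(u)\rangle=L_U\big(\Phi'(u)y,\,s(U)\big).
\]
The $A^a(u)$ are symmetric, $A^0(0)=\mathrm{Id}$, and $F(0)=0$. For any map $u$, with $\cE=dU-s(U)$,
\begin{equation}\label{resid}
\big\langle y,\,A^a(u)\partial_au-F(u)\big\rangle=L_U(\Phi'(u)y,\cE).
\end{equation}
Therefore every small solution of the augmented system solves the symmetric hyperbolic system
\begin{equation}\label{evol}
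A^0(u)\partial_tu+A^j(u)\partial_ju=F(u).
\end{equation}

\subsection{The system around the Minkowski solution}\label{sec_lin}

A bar denotes the pull-back to the slices, obtained by setting $dx^0=0$. We write $\bar d=dx^j\partial_j$, and $\bar\iota$ for the derivation $v_0\mapsto0$, $v_j\mapsto dx^j$. The constraint equations are
\begin{equation}\label{cons}
\cC(u):=\bar\cE=D^j(u)\partial_ju-\overline{s(\Phi(u))}=0,\qquad\text{where }D^j(u)y=dx^j\,\overline{\Phi'(u)y}.
\end{equation}
The linear part $s_0=s'(0)$ acts on each $\cU_k$ by
\[
s_0(y_1,y_2,y_3)=(\iota_fy_2,\;y_3+\mu fy_1,\;-\mu f\iota_fy_2),
\]
and $\bar s_0$ is given by the same formula with $\bar f,\bar\iota$. Pulling back \eqref{idE}, and noting that $P_1$ is linear, we see that $\cC=(\cC_1,\cC_2,\cC_3)$ satisfies, for every map $u$,
\begin{equation}\label{idC}
\bar\iota\,\cC_1=0,\qquad|(\bar d+\bar s_0)\cC|\lesssim|u|\,|\cC| .
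\end{equation}

We describe an element $(h,\omega,W)$ of $\bar\cU_0$ by matrices:
\[
h^a=h^a_jdx^j,\quad\omega^{0i}=\mathsf k_{ij}dx^j,\quad\omega^{ij}=\varepsilon_{ijl}\gamma_{ln}dx^n,\quad W^{ij}=\varepsilon_{ijl}\mathsf e_{ln}\Sigma^n,\quad W^{0i}=\mathsf b_{ij}\Sigma^j,
\]
where $\Sigma^l=\frac12\varepsilon_{lij}dx^idx^j$. Let $\bar\cT\subset\bar\cU_0$ be the space on which the pull-backs of the expressions \eqref{lin} vanish. It is defined by the conditions
\begin{equation}\label{Tbar}
(h^i_j)\text{ symmetric},\qquad\tr\gamma=\tr\mathsf k=0,\qquad\mathsf e,\mathsf b\text{ symmetric and traceless}.
\end{equation}

\begin{Lem}\label{lem_restr}
The map $y\mapsto\bar y$ is an isomorphism from $\cT$ onto $\bar\cT$.
\end{Lem}

\begin{proof}
If $\bar y=0$, then $dx^0y=0$, and $y=0$ by \eqref{pos}. By \eqref{Tbar}, $\dim\bar\cT=9+16+10=35$.
\end{proof}

In the rest of this subsection the spaces are complexified, and $\xi\in\R^3$ is identified with $\xi_jdx^j$. For $\tau\in\R$ and $y\in\cT$, set
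\[
\fd(\xi,\tau)y=(\ii\xi-\tau\bar s_0)\bar y .
\]
The symbol of the linearized constraints is $\fd(\xi):=\fd(\xi,1)$, and its principal part is $\fd(\xi,0)$.

\begin{Lem}\label{lem_exact}
For every $(\xi,\tau)\neq(0,0)$, the map $\fd(\xi,\tau)$ has rank $25$, and its range is
\[
\mathcal K=\big\{Y\in\bar\cU_1:\ (\ii\xi+\tau\bar s_0)Y=0,\ \ \bar\iota\,Y_1=0\big\}.
\]
\end{Lem}

\begin{proof}
On $\bar\cT$ we have $\bar\iota y_1=\bar\iota^2y_2=\bar\iota y_3=0$, hence $\bar s_0^2=0$. Multiplication by $\xi$ commutes with $\bar\iota$ and $\bar s_0$. It follows that the range is contained in $\mathcal K$.

\textbf{Case $\tau=0$.} After a rotation and a dilation, $\xi=dx^3$. An element of $\mathcal K$ has the form $Y=dx^3y$ with $y\in\bar\cU_0$. It prescribes the first two columns of $(h^a_j),\mathsf k,\gamma$ and the third columns of $\mathsf e,\mathsf b$, that is $8+12+6=26$ entries. The condition $\bar\iota Y_1=0$ reads $h^1_2=h^2_1$, so $\dim\mathcal K=25$. The remaining entries can be chosen so that \eqref{Tbar} holds. By Lemma \ref{lem_restr}, $Y$ is in the range.

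\textbf{Case $\tau\ne0$.} We may take $\tau=1$. On $\mathcal K$, the component $Y_3=-\ii\xi Y_2-\mu\bar fY_1$ is determined by the $12+18$ entries of $(Y_1,Y_2)$. These satisfy $\bar\iota Y_1=0$ and $\bar\iota Y_2=-\ii\xi Y_1$, which are five independent conditions since $\bar\iota:\bar\cA^{2,2}\to\bar\cA^{3,1}$ is onto. So $\dim\mathcal K\le25$, and it is enough to show that $\dim\ker\fd(\xi)\le10$.

The pull-back of an element of the kernel satisfies $\bar\iota\omega=\ii\xi h$ and $W=\ii\xi\omega-\mu\bar fh$. The first equation determines $\gamma$ from $(h^i_j)$, as for a Levi-Civita connection in dimension three. It also determines the antisymmetric part of $\mathsf k$ from $(h^0_j)$. The element is thus determined by $6+3+5=14$ parameters: $(h^i_j)$, $(h^0_j)$ and the symmetric part of $\mathsf k$. With $W$ given by the second equation, the conditions $\tr\mathsf e=0$ and $\mathsf b=\mathsf b^T$ become
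\[
(|\xi|^2+m^2)\,h^j_j=\xi_i\xi_jh^i_j,\qquad m^2h^0_l=\ii\,\xi_j\mathsf k_{jl}.
\]
The first is a nontrivial condition on $(h^i_j)$. The other three do not involve $(h^i_j)$ and are independent: if $\xi=0$ they read $h^0=0$, and if $\xi\ne0$ the map $\mathsf k\mapsto\mathsf k\xi$ is onto $\mathbb C^3$ on symmetric traceless matrices. So the kernel has dimension at most $10$.
\end{proof}

We now identify this kernel. For a real covector $\kappa=\kappa_adx^a$ with $\kappa^a\kappa_a=-m^2$, let
\[
E(\kappa)=\{y\in\cT:\ \ii\kappa y=s_0y\}.
\]
These are the amplitudes of the plane waves $e^{\ii\kappa_ax^a}y$ which solve the linearized system $du=s_0u$. Set
\[
\Lambda(\xi)=\sqrt{m^2+|\xi|^2},\qquad E^\pm(\xi)=E\big(\mp\Lambda(\xi)dx^0+\xi\big),\qquad\cL(\xi)=-\ii\xi_jA^j(0)+F'(0).
\]

\begin{Prop}\label{prop_modes}
The spaces $E^+(\xi)$ and $E^-(\xi)$ have dimension $5$, are orthogonal, and span $\ker\fd(\xi)$. On $E^\pm(\xi)$ we have $\cL(\xi)=\mp\ii\Lambda(\xi)$. The $h$ components of the corresponding plane waves solve \eqref{FP}.
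\end{Prop}

\begin{proof}
First let $\kappa=\kappa_0dx^0$ with $\kappa_0=\pm m$. For a symmetric traceless matrix $\epsilon=(\epsilon_{ij})$, set
\begin{equation}\label{rest}
\begin{gathered}
h^0=0,\qquad h^i=\epsilon_{ij}dx^j,\qquad\omega^{ij}=0,\qquad\omega^{0i}=\ii\kappa_0h^i,\\
W^{0i}=-\mu\,dx^0h^i,\qquad W^{ij}=\mu(dx^ih^j-dx^jh^i).
\end{gathered}
\end{equation}
Substitution shows that this is an element of $E(\kappa)$; by linearity and rotation invariance it is enough to check it for diagonal $\epsilon$. The Lorentz group acts simultaneously on the $dx^a$ and the $v_a$, preserving $f$, $\iota_f$, $\cT$ and $s_0$. Hence $\dim E(\kappa)\ge5$ for all $\kappa$.

Both spaces $E^\pm(\xi)$ lie in $\ker\fd(\xi)$, which has dimension $10$. An element of their intersection satisfies $dx^0y=0$, so it vanishes. Therefore they have dimension $5$ and span the kernel, and \eqref{rest} describes all of $E(\pm m\,dx^0)$. The last assertion of the proposition follows by Lorentz invariance. The value of $\cL$ follows from the linearization of \eqref{resid}.

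For the orthogonality, let $\vartheta$ be the time reflection $dx^0\mapsto-dx^0$, $v_0\mapsto-v_0$. By \eqref{pos}, the Hermitian form $(y,z)\mapsto\langle y,\vartheta z\rangle$ is a sum of complete contractions with $\eta$, so it is Lorentz invariant. On the element \eqref{rest} it takes the value
\[
6\mu^2|\epsilon|^2-4\mu m^2|\epsilon|^2+2\mu^2|\epsilon|^2=0 .
\]
By polarization and invariance, it vanishes identically on each $E(\kappa)$. Since $\vartheta E^+(\xi)=E^-(\xi)$, the two spaces are orthogonal.
\end{proof}

Let $\Pi^\pm(\xi)$ be the orthogonal projections on $E^\pm(\xi)$, let $\Pi^0=1-\Pi^+-\Pi^-$, and let $\fd^\dagger(\xi)$ be the Moore--Penrose inverse of $\fd(\xi)$. Then
\[
\Pi^0=\fd^\dagger\fd,\qquad\Pi^\pm=\tfrac12\big(1\pm\ii\Lambda^{-1}\cL\big)(1-\Pi^0).
\]
We say that a multiplier $q$ has order $n$ if $|\partial^\alpha q(\xi)|\lesssim_\alpha\langle\xi\rangle^{n-|\alpha|}$ on $\R^3$ for all $\alpha$. Since $\fd(\xi,\tau)$ has constant rank, its Moore--Penrose inverse is smooth and homogeneous of degree $-1$ on $\R^4\setminus\{0\}$. Restricting to $\tau=1$, we see that $\fd^\dagger$ has order $-1$, and that $\Pi^0,\Pi^\pm$ have order $0$.

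\begin{Def}
We set $u^\epsilon=\Pi^\epsilon(D)u$ for $\epsilon\in\{+,-,0\}$.
\end{Def}

Write \eqref{evol} as $\partial_tu=\cL(D)u+\cN(u)$, and write $\cC(u)=\fd(D)u+\cN'(u)$. Both $\cN(u)$ and $\cN'(u)$ have the form
\begin{equation}\label{quad}
q^0(u)+q^j(u)\partial_ju,\qquad q^0(u)=O(|u|^2),\quad q^j(u)=O(|u|),
\end{equation}
with smooth coefficients. A solution of \eqref{evol} and \eqref{cons} therefore satisfies
\begin{equation}\label{split}
\left\{\begin{array}{l}
(\partial_t\pm\ii\Lambda(D))u^\pm=\cN^\pm:=\Pi^\pm(D)\big(\cN(u)-\cL(D)\fd^\dagger(D)\cN'(u)\big),\\[3pt]
u^0=-\fd^\dagger(D)\cN'(u).
\end{array}\right.
\end{equation}

\subsection{Preservation of the constraints}\label{sec_pres}

We use the local theory of symmetric hyperbolic systems (\cite{Ka}, \cite[Chapter 16]{Ta}) in the following form. Let $k\ge4$ and $u_0\in H^k$ with $\nm{u_0}_{L^\infty}<r$. Then \eqref{evol} has a maximal solution $u\in C([0,T^*),H^k)\cap C^1([0,T^*),H^{k-1})$ with $|u|<r$. It is unique among Lipschitz solutions that are bounded in $L^2$ locally in time. Moreover $T^*=\infty$ if $\nm{u}_{W^{1,\infty}}$ stays bounded and $\nm{u}_{L^\infty}$ stays below $r/2$.

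\begin{Prop}\label{prop_pres}
If $r$ is small enough and $\cC(u_0)=0$, then $U=\Phi(u)$ solves the augmented system on $[0,T^*)$. In particular $\cC(u)=0$.
\end{Prop}

\begin{proof}
\textbf{Time components of the error.} We claim that there is a linear map $\Theta(u)$, smooth in $u$, such that for all $Y\in\cU_1$,
\begin{equation}\label{Theta}
\mathcal Z'(U)Y=0\ \text{ and }\ L_U(\Phi'(u)\,\cdot\,,Y)=0\quad\Longrightarrow\quad I_0Y=\Theta(u)\bar Y .
\end{equation}
Since $Y=\bar Y+dx^0I_0Y$, it suffices to show that the map
\[
\bar\cU_0\ni y\mapsto\big(\mathcal Z'(U)(dx^0y),\ L_U(\Phi'(u)\,\cdot\,,dx^0y)\big)
\]
is injective, and it is enough to do so at $u=0$. If the first component vanishes, then $y\in\bar\cT$ by \eqref{chain}. So $y=\bar z$ with $z\in\cT$, and $dx^0y=dx^0z$. The second component is then $\langle\cdot,z\rangle$, and its vanishing gives $z=0$.

\textbf{A damped system.} We solve, with the datum $u_0$,
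\begin{equation}\label{damped}
A^a(u)\partial_au-F(u)=\cD(u):=D^j(u)^*\partial_j\cC(u).
\end{equation}
Let $J_n$ be a sequence of Friedrichs mollifiers with even nonnegative kernels, and write $\tilde u=J_nu$. The equation
\[
A^0(\tilde u)\partial_tu=J_n\big(-A^j(\tilde u)\partial_j\tilde u+F(\tilde u)+\cD(\tilde u)\big)
\]
is an ordinary differential equation on $\{u\in H^4:\nm{u}_{L^\infty}<r\}$. In this proof, $C$ and $O(\cdot)$ may depend on a bound for $\nm{u}_{H^4}$, but not on $n$. With $\tilde\cC=\cC(\tilde u)$, we have $\nm{\partial_tu}_{H^2}\le C$ and $\nm{\partial_tu}_{H^3}\le C(1+\nm{\tilde\cC}_{H^4})$.

For $|\alpha|\le4$, we apply $\partial^\alpha$ and take the scalar product with $\partial^\alpha u$. By symmetry and the Moser estimates (Lemma \ref{lem_moser}), the terms with $A^j$, $F$ and $\partial_tA^0$ contribute $O(1)$. The commutator $[\partial^\alpha,A^0(\tilde u)]\partial_tu$ contributes $O(1+\nm{\tilde\cC}_{H^4})$. The same estimates give, in $L^2$,
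\[
\partial^\alpha\cD(\tilde u)=D^j(\tilde u)^*\partial_j\partial^\alpha\tilde\cC+O(\nm{\tilde\cC}_{H^4}),\qquad D^j(\tilde u)\partial_j\partial^\alpha\tilde u=\partial^\alpha\tilde\cC+O(1).
\]
After an integration by parts, the damping term therefore contributes $-\nm{\partial^\alpha\tilde\cC}_{L^2}^2+O(\nm{\tilde\cC}_{H^4})$. Summing over $\alpha$,
\[
\frac{d}{dt}\sum_{|\alpha|\le4}\int\langle A^0(\tilde u)\partial^\alpha u,\partial^\alpha u\rangle\,dx\le-2\nm{\tilde\cC}_{H^4}^2+C(1+\nm{\tilde\cC}_{H^4})\le C' .
\]
So the approximate solutions exist on an interval $[0,T]$ independent of $n$, where they are bounded in $H^4$ and Lipschitz with values in $H^2$. A subsequence converges in $C([0,T],H^3_{loc})$ to a solution of \eqref{damped} with the same bounds.

\textbf{The damping term vanishes.} Let $u$ be this solution. The identities \eqref{idE} and \eqref{idC} hold for it, by approximation of $u$ with smooth maps. Put $z=A^0(u)^{-1}\cD(u)$, so that $|z|\lesssim|\nabla\cC|$. By \eqref{idE} and \eqref{resid}, $Y=\cE-dx^0\Phi'(u)z$ satisfies the hypotheses of \eqref{Theta}. Hence
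\begin{equation}\label{E0}
I_0\cE=\Theta(u)\cC+\overline{\Phi'(u)z}.
\end{equation}
The $dx^0$ component of $d\cE=-s'(U)\cE$ reads $\partial_t\cC=\bar d(I_0\cE)+O(|\cE|)$, which gives
\[
\partial_t\cC=D^j(u)\partial_jz+O(|\cC|+|\nabla\cC|).
\]
Multiplying by $\cC$ and integrating by parts, we get, for some $c>0$,
\begin{equation}\label{gronw}
\frac{d}{dt}\nm{\cC}_{L^2}^2\le-c\nm{\cD}_{L^2}^2+C\nm{\cC}_{H^1}\nm{\cC}_{L^2}.
\end{equation}
By Lemma \ref{lem_exact} with $\tau=0$, the map $Y\mapsto(\fd(\xi,0)^*Y,\xi Y)$ is injective on $\{\bar\iota Y_1=0\}$ for $\xi\neq0$. With \eqref{idC} and Plancherel's theorem, this yields
\[
\nm{\nabla\cC}_{L^2}\lesssim\nm{D^j(0)^*\partial_j\cC}_{L^2}+\nm{\bar d\cC}_{L^2}\lesssim\nm{\cD}_{L^2}+r\nm{\nabla\cC}_{L^2}+\nm{\cC}_{L^2}.
\]
The middle term is absorbed if $r$ is small. Then \eqref{gronw} gives $\frac d{dt}\nm{\cC}_{L^2}^2\le C\nm{\cC}^2_{L^2}$, so $\cC=0$ on $[0,T]$. Consequently $\cD=0$ and $z=0$, and $\cE=0$ by \eqref{E0}.

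Thus $u$ solves \eqref{evol}, and it coincides with the maximal solution by uniqueness. The argument can be restarted from any time at which $\cC$ vanishes. The conclusion on $[0,T^*)$ follows by continuity.
\end{proof}

\subsection{Admissible initial data}\label{sec_data}

We fix an integer $N\ge15$ and set $\nm{u}_{X_0}=\nm{u}_{H^N}+\nm{\langle x\rangle^2u}_{H^5}$. The small admissible data are the maps $U_0=\Phi(u_0)$ with $\cC(u_0)=0$. The next statement shows that they carry all five polarizations of the graviton.

\begin{Prop}\label{prop_data}
Let $y:\R^3\to\cT$ be small in $X_0$ and satisfy the linear constraints $\fd(D)y=0$. There is a unique $u_0$, small in $X_0$, such that $\cC(u_0)=0$ and $u_0^++u_0^-=y$. It satisfies $\nm{u_0-y}_{X_0}\lesssim\nm{y}_{X_0}^2$. Every admissible datum which is small enough in $X_0$ is obtained in this way.
\end{Prop}

\begin{proof}
Any such $u_0$ must solve $u_0=y-\fd^\dagger(D)\cN'(u_0)$. By Plancherel's theorem and the Leibniz rule, a multiplier of order $n$ maps $H^k$ to $H^{k-n}$, with or without the weight $\langle x\rangle^2$. In view of \eqref{quad}, the map $u\mapsto\fd^\dagger(D)\cN'(u)$ is thus Lipschitz with constant $O(\delta)$ on the ball of small radius $\delta$ in $X_0$. It preserves real-valued maps. So the equation has a unique small solution, which satisfies the stated bound and $u_0^++u_0^-=y$.

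By construction $\fd^\dagger(D)\cC(u_0)=0$, that is, $\widehat\cC(\xi)$ is orthogonal to the range of $\fd(\xi)$. By Lemma \ref{lem_exact} and homogeneity in $(\xi,\tau)$, every $Y$ orthogonal to this range with $\bar\iota Y_1=0$ satisfies $\langle\xi\rangle|Y|\lesssim|(\ii\xi+\bar s_0)Y|$. Then \eqref{idC} gives $\nm{\cC}_{L^2}\lesssim\nm{u_0}_{L^\infty}\nm{\cC}_{L^2}$, and $\cC(u_0)=0$. The last assertion follows by taking $y=u_0^++u_0^-$.
\end{proof}

\section{Main result}\label{sec_main}

We can now give the precise form of Theorem \ref{th_intro}.

\begin{Theo}\label{th_main}
Assume \eqref{hyp} and let $N\ge15$. There is $\delta>0$ such that, for every admissible $U_0$ with $\nm{U_0}_{X_0}\le\delta$, the augmented system has a unique solution $U\in C(\R,H^N)\cap C^1(\R,H^{N-1})$ with $U(0)=U_0$. It satisfies
\[
\nm{U(t)}_{H^N}+\langle t\rangle^{3/2}\big(\nm{U(t)}_{W^{1,\infty}}+\nm{\partial_tU(t)}_{L^\infty}\big)\lesssim\nm{U_0}_{X_0}.
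\]
The metric $g=\eta_{ab}\theta^a\otimes\theta^b$ solves \eqref{dRGT} and is causally geodesically complete. There are $\cT$-valued solutions $U_{\pm\infty}$ of $dU=s_0U$, whose $h$ components solve \eqref{FP}, such that
\[
\nm{U(t)-U_{\pm\infty}(t)}_{H^{N-1}}\lesssim\langle t\rangle^{-1/2}\nm{U_0}_{X_0}^2\qquad\text{for }\pm t\ge0 .
\]
\end{Theo}

\begin{Rem}[Smallness in terms of the metric]
Suppose that $U_0$ is induced by a solution $g$ defined near $t=0$. The hypothesis holds as soon as $\langle x\rangle^2(g-\eta,\partial_tg)|_{t=0}$ is small in $H^{N+2}\times H^{N+1}$. Indeed these data control $h$ and $\omega$, and then $\bar W$ through the constraints. The map $W\mapsto(\bar W,\iota_fW,fW)$ is injective by Lemma \ref{lem_restr}, so the relations $P_3=Q_3=0$ give $W$ as a smooth function of $(h,\bar W)$.
\end{Rem}

\begin{Rem}[Scope]
The constant $\delta$ depends on the $\beta_n$, and we claim no uniformity as $m\to0$. We also do not claim that the characteristic cones lie inside the light cone of $g$, so there is no conflict with the superluminal propagation discussed in \cite{DSWZ}.
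\end{Rem}

\subsection{Statement of the a priori estimate}

Let $(\Delta_j)_{j\ge0}$ be an inhomogeneous Littlewood--Paley decomposition, and $\nm{\phi}_{B^\sigma_{p,1}}=\sum_j2^{\sigma j}\nm{\Delta_j\phi}_{L^p}$. We have $H^3\subset B^1_{\infty,1}\subset W^{1,\infty}$ and $\langle x\rangle^{-2}H^5\subset W^{5,1}\subset B^4_{1,1}$. Multipliers of order $0$ are bounded on $H^k$ and on these Besov spaces. For a solution on $[0,T]$, set
\[
\nm{u}_{X,T}=\sup_{0\le t\le T}\Big(\nm{u(t)}_{H^N}+\langle t\rangle^{3/2}\nm{u(t)}_{B^1_{\infty,1}}\Big).
\]

\begin{Prop}[A priori estimate]\label{prop_apriori}
Let $u\in C([0,T],H^N)$ solve \eqref{evol} and \eqref{cons}, with $|u|<r$ and $\nm{u}_{X,T}\le1$. Then, with $C$ independent of $T$,
\[
\nm{u}_{X,T}\le C\nm{u_0}_{X_0}+C\nm{u}_{X,T}^{3/2}.
\]
\end{Prop}

Let us deduce global existence. Write $U_0=\Phi(u_0)$, so that $\nm{u_0}_{X_0}\lesssim\nm{U_0}_{X_0}$, and let $u$ be the maximal solution of \eqref{evol}. It satisfies \eqref{cons} by Proposition \ref{prop_pres}. The function $T\mapsto\nm{u}_{X,T}$ is continuous and is $O(\delta)$ at $T=0$. For $\delta$ small, Proposition \ref{prop_apriori} forces $\nm{u}_{X,T}\le2C\nm{u_0}_{X_0}$ for all $T<T^*$. Hence $T^*=\infty$.

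The bounds on $U=\Phi(u)$ follow, using \eqref{evol} for $\partial_tU$. Negative times are covered by the symmetry $U(t,x)\mapsto\vartheta U(-t,x)$ of the augmented system. Uniqueness follows from uniqueness for \eqref{evol}, and $g$ solves \eqref{dRGT} by Proposition \ref{prop_equiv}. The remaining assertions are proved in Section \ref{sec_asym}.

In Sections \ref{sec_energy} and \ref{sec_decay}, $u$ is as in Proposition \ref{prop_apriori}, and we write $\nm{u}_X$ for $\nm{u}_{X,T}$.

\section{General inequalities}\label{sec_ineq}

\subsection{Functional inequalities}

\begin{Lem}[Moser estimates, {\cite[Chapter 13]{Ta}}]\label{lem_moser}
Let $k\ge1$ and $|\alpha|\le k$. Then
\begin{align*}
\nm{\phi\psi}_{H^k}&\lesssim\nm{\phi}_{L^\infty}\nm{\psi}_{H^k}+\nm{\phi}_{H^k}\nm{\psi}_{L^\infty},\\
\nm{[\partial^\alpha,\phi]\psi}_{L^2}&\lesssim\nm{\nabla\phi}_{L^\infty}\nm{\psi}_{H^{k-1}}+\nm{\nabla\phi}_{H^{k-1}}\nm{\psi}_{L^\infty}.
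\end{align*}
If $q$ is smooth, $q(0)=0$ and $|u|<r$, then $\nm{q(u)}_{H^k}\lesssim_q\nm{u}_{H^k}$.
\end{Lem}

\begin{Lem}[Dispersion for the Klein--Gordon equation]\label{lem_disp}
We have
\[
\nm{e^{\pm\ii t\Lambda(D)}\phi}_{B^1_{\infty,1}}\lesssim\langle t\rangle^{-3/2}\nm{\phi}_{B^4_{1,1}}.
\]
\end{Lem}

For $|t|\ge1$ this follows from the classical estimate $\nm{e^{\pm\ii t\Lambda(D)}\Delta_j\phi}_{L^\infty}\lesssim|t|^{-3/2}2^{5j/2}\nm{\Delta_j\phi}_{L^1}$, see \cite{GV}. For $|t|\le1$ it follows from Bernstein's inequality, which gives the factor $2^{3j}$.

\subsection{Inequalities with a symbol}

For $\epsilon,\epsilon_1,\epsilon_2\in\{+,-\}$ and $\zeta=(\xi_1,\xi_2)\in\R^6$, let
\[
\varphi^{\epsilon,\epsilon_1\epsilon_2}(\zeta)=\epsilon\Lambda(\xi_1+\xi_2)-\epsilon_1\Lambda(\xi_1)-\epsilon_2\Lambda(\xi_2).
\]

\begin{Lem}[Absence of time resonances]\label{lem_phase}
For all choices of signs, $|\partial^\alpha(1/\varphi)|\lesssim_\alpha\langle\zeta\rangle^{1+|\alpha|}$.
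\end{Lem}

\begin{proof}
By the Cauchy--Schwarz inequality,
\[
(\Lambda(\xi)+\Lambda(\xi'))^2-\Lambda(\xi+\xi')^2=m^2+2\big(\Lambda(\xi)\Lambda(\xi')-\xi\cdot\xi'\big)\ge3m^2 .
\]
Up to a sign, $\varphi$ is either a sum of three positive terms, or has the form $\Lambda(\xi)+\Lambda(\xi')-\Lambda(\xi+\xi')$ with $|\xi|+|\xi'|\lesssim|\zeta|$. So $|\varphi|\gtrsim\langle\zeta\rangle^{-1}$. All the derivatives of $\varphi$ of positive order are bounded, and the lemma follows.
\end{proof}

Let $T_b$ be the bilinear Fourier multiplier with symbol $b(\xi_1,\xi_2)$, normalized by $T_1(\phi,\psi)=\phi\psi$.

\begin{Lem}\label{lem_bil}
If $|\partial^\alpha b(\zeta)|\lesssim\langle\zeta\rangle^6$ for $|\alpha|\le4$, then
\begin{align*}
\nm{T_b(\phi,\psi)}_{B^4_{1,1}}&\lesssim\nm{\phi}_{H^{14}}\nm{\psi}_{H^{14}},\\
\nm{T_b(\phi,\psi)}_{B^1_{\infty,1}}&\lesssim\nm{\phi}_{H^{12}}\nm{\psi}_{L^\infty}+\nm{\phi}_{L^\infty}\nm{\psi}_{H^{12}}.
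\end{align*}
\end{Lem}

\begin{proof}
We write $T_b(\phi,\psi)=\sum_jT_b(\Delta_j\phi,\Delta_{\le j}\psi)+\sum_jT_b(\Delta_{<j}\phi,\Delta_j\psi)$. The two sums are treated alike, so we consider the first. In its $j$-th term, $b$ can be replaced by $b_j=\chi(2^{-j}\zeta)b$ for a fixed cutoff $\chi$. Since $4>6/2$,
\[
\nm{\mathcal F^{-1}b_j}_{L^1(\R^6)}\lesssim\nm{b_j}_{H^4(\R^6)}\lesssim2^{9j}.
\]
So $T_{b_j}$ maps $L^2\times L^2$ to $L^1$, and $L^\infty\times L^\infty$ to $L^\infty$, with norm $O(2^{9j})$. Its output has frequencies $O(2^j)$. The two norms are thus bounded by
\[
\sum_j2^{13j}\nm{\Delta_j\phi}_{L^2}\nm{\psi}_{L^2}\qquad\text{and}\qquad\sum_j2^{10j}\nm{\Delta_j\phi}_{L^\infty}\nm{\psi}_{L^\infty}.
\]
We conclude with $\nm{\Delta_j\phi}_{L^\infty}\lesssim2^{3j/2}\nm{\Delta_j\phi}_{L^2}$.
\end{proof}

\section{Energy and \texorpdfstring{$u^0$}{u0} estimates}\label{sec_energy}

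\subsection{Estimates for \texorpdfstring{$u^0$}{u0}}

\begin{Prop}\label{prop_u0}
We have
\[
\nm{u^0(t)}_{H^N}+\nm{\cN^\pm(t)}_{H^{N-1}}\lesssim\langle t\rangle^{-3/2}\nm{u}_X^2 .
\]
\end{Prop}

\begin{proof}
By \eqref{quad} and Lemma \ref{lem_moser}, the $H^{N-1}$ norms of $\cN(u)$ and $\cN'(u)$ are $O(\nm{u}_{W^{1,\infty}}\nm{u}_{H^N})$. We insert this in \eqref{split}, where $\fd^\dagger$ has order $-1$, while $\Pi^\pm$ and $\cL\fd^\dagger$ have order $0$.
\end{proof}

\subsection{Energy estimate}

The matrix $F'(0)$ need not be skew-symmetric, so the standard estimate for \eqref{evol} would allow exponential growth. The constraint equations rule this out.

\begin{Prop}\label{prop_energy}
We have $\nm{u(t)}_{H^N}^2\lesssim\nm{u_0}_{H^N}^2+\nm{u}_X^3$.
\end{Prop}

\begin{proof}
Let $\mathcal H=\sum_{|\alpha|\le N}\int\langle A^0(u)\partial^\alpha u,\partial^\alpha u\rangle\,dx$, which is comparable to $\nm{u}_{H^N}^2$. By \eqref{evol}, $\nm{\partial_tu}_{L^\infty}\lesssim\nm{u}_{W^{1,\infty}}$ and $\nm{\partial_tu}_{H^{N-1}}\lesssim\nm{u}_{H^N}$. Lemma \ref{lem_moser} then gives, for $|\alpha|\le N$,
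\[
\nm{A^a(u)\partial_a\partial^\alpha u-F'(0)\partial^\alpha u}_{L^2}\lesssim\nm{u}_{W^{1,\infty}}\nm{u}_{H^N}.
\]
The $L^2$ energy identity for symmetric systems with Lipschitz coefficients yields
\[
\frac{d\mathcal H}{dt}=2\sum_{|\alpha|\le N}\int\langle F'(0)\partial^\alpha u,\partial^\alpha u\rangle\,dx+O\big(\nm{u}_{W^{1,\infty}}\nm{u}_{H^N}^2\big).
\]
Let $y=y^++y^-$ with $y^\pm\in E^\pm(\xi)$. Since the $A^j(0)$ are symmetric, Proposition \ref{prop_modes} shows that
\[
\mathrm{Re}\,\langle F'(0)y,y\rangle=\mathrm{Re}\,\langle\cL(\xi)y,y\rangle=\mathrm{Re}\,\big\langle-\ii\Lambda(\xi)(y^+-y^-),\,y^++y^-\big\rangle=0 .
\]
By Plancherel's theorem, the part of the quadratic term which involves only $u^++u^-$ vanishes. What remains is $O(\nm{u^0}_{H^N}\nm{u}_{H^N})$. With Proposition \ref{prop_u0}, we get $|d\mathcal H/dt|\lesssim\langle t\rangle^{-3/2}\nm{u}_X^3$, which is integrable in time.
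\end{proof}

\section{Estimate of the \texorpdfstring{$B^1_{\infty,1}$}{Besov} norm}\label{sec_decay}

\begin{Prop}\label{prop_decay}
We have $\langle t\rangle^{3/2}\nm{u(t)}_{B^1_{\infty,1}}\lesssim\nm{u_0}_{X_0}+\nm{u}_X^2$.
\end{Prop}

Together with Proposition \ref{prop_energy}, this proves Proposition \ref{prop_apriori}. The part $u^0$ is controlled by Proposition \ref{prop_u0}, so we fix $\epsilon\in\{+,-\}$ and consider $u^\epsilon$.

We expand the coefficients in \eqref{quad} by Taylor's formula. This gives $\cN^\epsilon=T_{n^\epsilon}(u,u)+\cN_3^\epsilon$, where $\cN_3^\epsilon$ is at least cubic. The tensor-valued symbol $n^\epsilon$ is a finite sum of products of a multiplier of order $0$ in $\xi_1+\xi_2$ with a polynomial of degree at most $1$. In particular $|\partial^\alpha n^\epsilon|\lesssim_\alpha\langle\zeta\rangle$. We write
\[
\cN^\epsilon=\sum_{\epsilon_1,\epsilon_2\in\{+,-\}}T_{n^\epsilon}(u^{\epsilon_1},u^{\epsilon_2})+\mathcal R^\epsilon,\qquad
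\mathcal R^\epsilon=T_{n^\epsilon}(u^0,u)+T_{n^\epsilon}(u-u^0,u^0)+\cN_3^\epsilon .
\]

\subsection{\texorpdfstring{$\pm0$, $0\pm$ and $00$}{+/- 0, 0 +/- and 00} interactions, and cubic terms}

Up to multipliers of order $0$, the first two terms of $\mathcal R^\epsilon$ are ordinary products with at most one derivative. Likewise, $\cN^\epsilon_3$ is made of products $q(u)\,\partial^\alpha u$ with $|\alpha|\le1$ and $q(u)=O(|u|^2)$. By Lemma \ref{lem_moser}, $\nm{q(u)}_{H^5}\lesssim\nm{u}_{L^\infty}\nm{u}_{H^5}$. A product of two $H^5$ functions lies in $W^{5,1}\subset B^4_{1,1}$. Hence, by Proposition \ref{prop_u0},
\begin{equation}\label{estR}
\nm{\mathcal R^\epsilon}_{B^4_{1,1}}\lesssim\nm{u^0}_{H^6}\nm{u}_{H^6}+\nm{u}_{L^\infty}\nm{u}_{H^6}^2\lesssim\langle t\rangle^{-3/2}\nm{u}_X^3 .
\end{equation}

\subsection{\texorpdfstring{$\pm\pm$}{+/- +/-} interactions}

We remove these terms by a normal form. For each pair $(\epsilon_1,\epsilon_2)$, the symbol $b=n^\epsilon/(\ii\varphi^{\epsilon,\epsilon_1\epsilon_2})$ satisfies the hypothesis of Lemma \ref{lem_bil}, by Lemma \ref{lem_phase}. Set
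\[
\mathcal B^\epsilon=\sum_{\epsilon_1,\epsilon_2}T_b(u^{\epsilon_1},u^{\epsilon_2}).
\]
From \eqref{split},
\begin{equation}\label{nf}
(\partial_t+\ii\epsilon\Lambda(D))(u^\epsilon-\mathcal B^\epsilon)=\mathcal R^\epsilon-\sum_{\epsilon_1,\epsilon_2}\Big(T_b(\cN^{\epsilon_1},u^{\epsilon_2})+T_b(u^{\epsilon_1},\cN^{\epsilon_2})\Big).
\end{equation}
Since $N-1\ge14$, Lemma \ref{lem_bil}, Proposition \ref{prop_u0} and \eqref{estR} bound the right-hand side in $B^4_{1,1}$ by a multiple of $\langle t\rangle^{-3/2}\nm{u}_X^3$. As $\nm{u^\pm}_{L^\infty}\lesssim\nm{u}_{B^1_{\infty,1}}$, Lemma \ref{lem_bil} also gives
\[
\nm{\mathcal B^\epsilon(t)}_{B^1_{\infty,1}}\lesssim\langle t\rangle^{-3/2}\nm{u}_X^2,\qquad
\nm{u^\epsilon(0)-\mathcal B^\epsilon(0)}_{B^4_{1,1}}\lesssim\nm{u_0}_{X_0}+\nm{u}_X^2 .
\]
We apply Duhamel's formula to \eqref{nf} and use Lemma \ref{lem_disp}:
\[
\nm{u^\epsilon(t)}_{B^1_{\infty,1}}\lesssim\langle t\rangle^{-3/2}\big(\nm{u_0}_{X_0}+\nm{u}_X^2\big)+\nm{u}_X^3\int_0^t\langle t-t'\rangle^{-3/2}\langle t'\rangle^{-3/2}\,dt' .
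\]
The integral is $O(\langle t\rangle^{-3/2})$ and $\nm{u}_X\le1$. This proves Proposition \ref{prop_decay}. \qed

\section{Scattering and geodesic completeness}\label{sec_asym}

We finish the proof of Theorem \ref{th_main}. Let $u$ be the global solution and $\delta_0=\nm{U_0}_{X_0}$.

\paragraph{Scattering}
By time reflection, we only consider $t\to+\infty$. By \eqref{split} and Proposition \ref{prop_u0}, the profiles $\psi^\pm=e^{\pm\ii t\Lambda(D)}u^\pm$ satisfy $\nm{\partial_t\psi^\pm}_{H^{N-1}}\lesssim\delta_0^2\langle t\rangle^{-3/2}$. They converge in $H^{N-1}$, at the rate $\delta_0^2\langle t\rangle^{-1/2}$, to limits $\psi_\infty^\pm$ whose Fourier transforms take values in $E^\pm(\xi)$. These limits are complex conjugate, as are $u^+$ and $u^-$. Set
\[
U_{+\infty}(t)=e^{-\ii t\Lambda(D)}\psi_\infty^++e^{\ii t\Lambda(D)}\psi_\infty^- .
\]
This is a real solution of $dU=s_0U$, and its $h$ component solves \eqref{FP} by Proposition \ref{prop_modes}. The remaining parts of $U$, namely $u^0$ and $\Phi(u)-u$, are $O(\delta_0^2\langle t\rangle^{-3/2})$ in $H^N$. This gives the stated convergence. Since $g_{ab}-\eta_{ab}=2h_{ab}+O(|h|^2)$, the metric perturbation is asymptotic to twice the $h$ component of $U_{+\infty}$.

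\paragraph{Completeness}
We have $|g-\eta|+|\partial g|\lesssim\delta_0\langle t\rangle^{-3/2}$. Let $\lambda\mapsto(t(\lambda),x(\lambda))$ be an affinely parametrized causal geodesic. Since $g$ is uniformly close to $\eta$, we have $\dot t\ne0$ and $|\dot x|\le2|\dot t|$. The geodesic equation then gives
\[
\Big|\frac{d}{d\lambda}\log|\dot t|\Big|\lesssim\delta_0\langle t\rangle^{-3/2}|\dot t| .
\]
As $t$ is monotone along the curve, $\log|\dot t|$ has total variation $O(\delta_0)$. The velocity is therefore bounded, and on bounded intervals of $\lambda$ the geodesic stays in a compact subset of the tangent bundle. It is thus defined for all $\lambda\in\R$. \qed

\begin{thebibliography}{dRKTW23}

\bibitem[Anj23]{An} P. Anjolras, \emph{Stability of the constant states in the augmented Born-Infeld system}, arXiv preprint, October 2023.

\bibitem[BD72]{BD} D. G. Boulware and S. Deser, \emph{Can gravitation have a finite range?}, Phys. Rev. D 6 (1972), 3368--3382.

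\bibitem[Bre04]{Br} Y. Brenier, \emph{Hydrodynamic structure of the augmented Born-Infeld equations}, Arch. Ration. Mech. Anal. 172 (2004), 65--91.

\bibitem[Chr00]{Ch} D. Christodoulou, \emph{The action principle and partial differential equations}, Princeton University Press, 2000.

\bibitem[CK93]{CK} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.

\bibitem[DMZ13]{DMZ} C. Deffayet, J. Mourad and G. Zahariade, \emph{Covariant constraints in ghost free massive gravity}, JCAP 01 (2013), 032.

\bibitem[dR26]{dR} C. de Rham, \emph{Massive Gravity @ 15}, arXiv:2607.15507.

\bibitem[dRGT11]{dRGT} C. de Rham, G. Gabadadze and A. J. Tolley, \emph{Resummation of massive gravity}, Phys. Rev. Lett. 106 (2011), 231101.

\bibitem[dRKTW23]{dRKTW} C. de Rham, J. Ko\.zuszek, A. J. Tolley and T. Wiseman, \emph{Dynamical formulation of ghost-free massive gravity}, Phys. Rev. D 108 (2023), 084052.

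\bibitem[DSWZ14]{DSWZ} S. Deser, M. Sandora, A. Waldron and G. Zahariade, \emph{Covariant constraints for generic massive gravity and analysis of its characteristics}, arXiv:1408.0561.

\bibitem[Fis04]{Fi} D. R. Fiske, \emph{Toward making the constraint hypersurface an attractor in free evolution}, Phys. Rev. D 69 (2004), 047501.

\bibitem[Fri96]{Fr} H. Friedrich, \emph{Hyperbolic reductions for Einstein's equations}, Class. Quantum Grav. 13 (1996), 1451--1469.

\bibitem[GV85]{GV} J. Ginibre and G. Velo, \emph{Time decay of finite energy solutions of the non linear Klein-Gordon and Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 43 (1985), 399--442.

\bibitem[HaR12]{HR} S. F. Hassan and R. A. Rosen, \emph{Resolving the ghost problem in nonlinear massive gravity}, Phys. Rev. Lett. 108 (2012), 041101.

\bibitem[HiR12]{HiR} K. Hinterbichler and R. A. Rosen, \emph{Interacting spin-2 fields}, JHEP 07 (2012), 047.

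\bibitem[IP22]{IP} A. D. Ionescu and B. Pausader, \emph{The Einstein-Klein-Gordon coupled system: global stability of the Minkowski solution}, Princeton University Press, 2022.

\bibitem[Kat75]{Ka} T. Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Ration. Mech. Anal. 58 (1975), 181--205.

\bibitem[KW24]{KW} J. Ko\.zuszek and T. Wiseman, \emph{Well-posedness of minimal dRGT massive gravity}, arXiv:2410.19491.

\bibitem[LM16]{LM} P. G. LeFloch and Y. Ma, \emph{The global nonlinear stability of Minkowski space for self-gravitating massive fields}, Comm. Math. Phys. 346 (2016), 603--665.

\bibitem[LR10]{LR} H. Lindblad and I. Rodnianski, \emph{The global stability of Minkowski space-time in harmonic gauge}, Ann. of Math. 171 (2010), 1401--1477.

\bibitem[Mar87]{Ma} B. Marder, \emph{A method for incorporating Gauss' law into electromagnetic PIC codes}, J. Comput. Phys. 68 (1987), 48--55.

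\bibitem[Sha85]{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein-Gordon equations}, Comm. Pure Appl. Math. 38 (1985), 685--696.

\bibitem[Tay11]{Ta} M. E. Taylor, \emph{Partial differential equations III. Nonlinear equations}, second edition, Springer, 2011.

\bibitem[Vol14]{Vo} M. S. Volkov, \emph{Stability of Minkowski space in ghost-free massive gravity theory}, Phys. Rev. D 90 (2014), 024028.

\end{thebibliography}

\end{document}
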